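# Random strings in thin tubes and their pinning at the vertices of graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic heat equation, driven by space–time white noise, whose equilibrium is the law of a diffusion confined to thin tubes around a spider graph. At each fixed time the solution converges to Walsh's Brownian motion, which passes freely through the vertex. We prove that, if the spider has sufficiently many thin branches, the string nevertheless cannot move through the vertex. Its contact set with the vertex freezes, and its excursions converge in probability to independent stochastic heat equations with reflection. The contact set stays frozen for polynomially long times, so the relaxation exponent is strictly larger than the Rouse value 2. For such spiders, Walsh's Brownian motion has no ergodic Langevin dynamics and is not a Malliavin differentiable functional of any Gaussian noise.

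## 1. Introduction

This paper deals with random strings, that is, solutions of stochastic heat equations, which are confined to a system of thin tubes, and with their behavior as the tubes collapse to a graph. For a single diffusing particle the corresponding limit is well understood. Freidlin and Wentzell [8] treated reflecting walls, and Albeverio and Kusuoka [1] treated confining potentials. In both cases the limit is a diffusion on the graph with weighted Kirchhoff conditions, which on a spider is Walsh's Brownian motion [3]. For the related spectral problem with Dirichlet walls, see [12, 17].

There are two reasons to ask the same question for strings. First, a random string is the continuum Rouse model of a polymer [9], and one wants to know whether a junction of narrow channels which lets particles pass also lets polymers pass. Second, confinement is a natural way to construct a stochastic heat equation with values in a singular space, and hence a stochastic quantization of the processes found in [1, 8].

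For smooth target manifolds, strings were constructed by Funaki [10] for regular noise. The case of white noise was treated by Bruned, Gabriel, Hairer and Zambotti [5] and by Röckner, Wu, Zhu and Zhu [21]. Under a lower Ricci bound the Dirichlet form on path space satisfies a logarithmic Sobolev inequality [11, 21], so the string is ergodic.

For singular targets, the work known to us concerns scalar equations. It includes the reflected equation of Nualart and Pardoux [18, 23], the skew equation of Bounebache and Zambotti [4], and the Bessel equations and wetting models of [7, 6]. The closest limit theorem is due to Labbé, Le Guerch and Zambotti [15], who obtain the reflected equation from the skew one. There the wall is already present in the limit of the invariant measures. We know of no earlier limit theorem for white-noise strings with values in a branching space.

These results suggest that the string should converge to an ergodic evolution of Walsh paths. We show that this is false when the vertex has many thin branches, and we identify the limit. A wall appears which the invariant measure does not show. Informally, to move an end of a long excursion the string must push aside the smaller excursions which accumulate there on every scale. On a line, neighboring excursions can merge instead. With many branches they rarely lie in the same branch, and the friction diverges.

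In Section 2 we construct the string and obtain a polynomial rate in the theorem of [1].

Section 3 contains the main step. We construct functionals which recognize the branch occupied by a path and have exponentially small Dirichlet energy (Proposition 3.3). Iterating a construction of fixed scale ratio is familiar from resistance estimates on fractals and from conformal dimension [2, 14]. The new ingredient is a weight by which small excursions screen the ends of large ones.

In Section 4 we treat $N$-spiders. The hypothesis holds for $N$ equal tubes as soon as $N$ exceeds an absolute constant, for any directions and any admissible junction. It also holds for any spider after attaching sufficiently thin side tubes of arbitrarily small total cross-section. We prove convergence in probability to independent reflected equations on the excursion intervals of the initial path (Theorem 4.2). We then show that a string of length $L$ in fixed tubes has not relaxed at time $L^{2+c}$ for some $c>0$ (Theorem 4.3). We also obtain a counterpart of Tsirelson's theorem [22], with differentiability in place of adaptedness (Theorem 4.4). Section 5 extends the pinning to general graphs.

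Some hypothesis on the vertex is necessary, since a straight tube does not pin. Our threshold for $N$ is very large, and small degrees such as $N=3$ remain open.

Throughout, $x\in[0,1]$ is the position along the string and $t$ is time. We write $\mathcal C=C([0,1];\mathbb R^n)$ and $H=L^2([0,1];\mathbb R^n)$, and $\|\cdot\|$ is the norm of $H$. The class $\mathcal D$ consists of the continuously Fréchet differentiable functions on $H$ with bounded gradient. For $I=[x_0,x_0+s]$ we put $w^I(x)=s^{-1/2}w(x_0+sx)$, so that $\|w^I\|=s^{-1}\|w\|_{L^2(I)}$.

## 2. Strings in thin tubes

Let $n\ge2$, let $e_1,\dots,e_N$ be distinct unit vectors of $\mathbb R^n$, and let $\Gamma$ be the union of the branches $I_i=\{se_i:s\ge0\}$, with vertex $O$. Walsh's Brownian motion with weights $p_i>0$, $\sum p_i=1$, is obtained from a reflected Brownian motion by sending each excursion independently to $I_i$ with probability $p_i$. Let $\mu$ be its law on $\mathcal C$ when it starts from $O$.

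We take a domain $\Omega\ni O$ and a potential $U\ge 0$ as in [1, Section 3], and recall the properties that we use. The boundary of $\Omega$ is $C^2$. For some $\kappa$, the domain is the disjoint union of a bounded junction $\Omega_0$ and the tubes
$$\Omega_i=\{y:\langle y,e_i\rangle>\kappa,\ d(y,I_i)<c_i\},$$
whose lateral boundaries lie in $\partial\Omega$. On $\Omega_i$ we have $U(y)=u_i(d(y,I_i)/c_i)$. With $\varrho=d(\cdot,\partial\Omega)$,
$$-\langle\nabla U,\nabla\varrho\rangle\to\infty,\qquad U/|\log\varrho|\to\infty\qquad\text{as }\varrho\to0. \tag{2.1}$$
We assume in addition that $U$ is smooth in $\Omega$ and that
$$V:=\tfrac12(|\nabla U|^2-\Delta U)\ge-C,\qquad |\nabla U|+|\nabla V|\le C\varrho^{-C}. \tag{2.2}$$
An example is $U=1/\phi-1$, where $\phi\le1$ is a smooth defining function of $\Omega$ equal to $1-d(y,I_i)^2/c_i^2$ on $\Omega_i$.

Put $\Omega^\varepsilon=\varepsilon\Omega$, $\Omega_i^\varepsilon=\varepsilon\Omega_i$, $U^\varepsilon=U(\cdot/\varepsilon)$ and $V^\varepsilon=\varepsilon^{-2}V(\cdot/\varepsilon)$. With a Wiener process $W$, let
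$$dX^\varepsilon(x)=dW(x)-\nabla U^\varepsilon(X^\varepsilon(x))\,dx,\qquad X^\varepsilon(0)=O,$$
and let $\mu^\varepsilon$ be the law of $X^\varepsilon$ on $\mathcal C$. By [1, Lemma 3.1 and Theorem 3.8], $X^\varepsilon$ never leaves $\Omega^\varepsilon$ and converges in law, locally uniformly, to a Walsh Brownian motion. If all the $u_i$ coincide, its weights are proportional to $c_i^{n-1}$.

Let $h^\varepsilon(y)=\langle y,e_i\rangle-\kappa\varepsilon$ on $\Omega_i^\varepsilon$ for $i\geq 1$, and $h^\varepsilon=0$ on $\Omega_0^\varepsilon$. Inside a tube $h^\varepsilon(X^\varepsilon)$ moves as a Brownian motion. Hence
$$h^\varepsilon(y)\le|y|\le h^\varepsilon(y)+C\varepsilon,\qquad \|X^\varepsilon\|_\infty\le C\varepsilon+2\|W\|_\infty. \tag{2.3}$$

The string is the Langevin dynamics of $\mu^\varepsilon$, started in equilibrium:
$$\partial_tY^\varepsilon=\tfrac12\partial_x^2Y^\varepsilon-\tfrac12\nabla V^\varepsilon(Y^\varepsilon)+\xi,\qquad Y^\varepsilon(0,\cdot)=X^\varepsilon. \tag{2.4}$$
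Here $\xi$ is an $\mathbb R^n$-valued space–time white noise independent of $X^\varepsilon$, and both ends of the string are held at their initial positions.

We call a stationary $H$-valued process $Y$ with marginal $\nu$ a *Langevin process* if
$$E|F(Y(t))-F(Y(0))|^q\le C_0\,t^{q/2}\int\|\nabla F\|^q\,d\nu,\qquad F\in\mathcal D,\quad q=2,4, \tag{2.5}$$
where $C_0$ is a fixed, sufficiently large constant. By the Lyons–Zheng decomposition [16], this includes every conservative symmetric diffusion whose Dirichlet form extends $\frac12\int\|\nabla F\|^2d\nu$, whichever extension is chosen.

**Lemma 2.1.** *Equation (2.4) has a unique global continuous solution with values in $\Omega^\varepsilon$. It is a reversible Langevin process with marginal $\mu^\varepsilon$.*

*Proof.* Fix $\varepsilon$; constants may depend on it. By Girsanov's theorem, the density of $\mu^\varepsilon$ with respect to Wiener measure is
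$$\exp\Big(U^\varepsilon(O)-U^\varepsilon(w(1))-\int_0^1V^\varepsilon(w)\,dx\Big)\mathbf 1_{\{w([0,1])\subset\Omega^\varepsilon\}}.$$
Exhaust $\Omega^\varepsilon$ by relatively compact open sets $D_m$, and take $V_m\in C_c^\infty(\mathbb R^n)$ equal to $V^\varepsilon$ on $D_m$. For given end values, the equation with potential $V_m$ is well posed and symmetric for the Brownian bridge weighted by $\exp(-\int V_m)$; see [9, 13]. Killing the solution when it leaves $D_m$ preserves symmetry.

Integrate over $w(1)$ and let $m\to\infty$. It follows that the maximal solution of (2.4), with lifetime $\tau_\infty$, is a $\mu^\varepsilon$-symmetric sub-Markov process. Therefore $P(Y^\varepsilon(t)\in\cdot,\ t<\tau_\infty)\le\mu^\varepsilon$, and the Markov property gives $P(\tau_\infty\le m\tau)\le mP(\tau_\infty\le\tau)$. For global existence it suffices to show that $P(\tau_\infty\le\tau)=o(\tau)$.

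Let $r=\tau^\beta$. By (2.2), $\exp(U^\varepsilon(X^\varepsilon(x))-Cx)$ is a supermartingale. By (2.1), the probability that $X^\varepsilon$ comes within $2r$ of the boundary is therefore $O(r^q)$ for every $q$. Outside this event, $X^\varepsilon-W$ is $Cr^{-C}$-Lipschitz.

Let $\Xi$ be the stochastic convolution of $\xi$. For $t\le\tau$, as long as the string stays at distance at least $r$ from the boundary, the mild equation gives
$$\|Y^\varepsilon(t)-X^\varepsilon\|_\infty\le C\tau^{1/8}(\|W\|_{C^{1/4}}+r^{-C})+\sup_{s\le\tau}\|\Xi(s)\|_\infty+C\tau r^{-C}.$$
The $1/8$-Hölder norm of $\Xi$ and the $1/4$-Hölder norm of $W$ have Gaussian tails. For small $\beta$ the right side is thus less than $r/2$ with probability $1-o(\tau)$. This proves global existence, and hence stationarity and reversibility.

Let $F$ be a smooth cylinder function built from test functions in $C_c^\infty((0,1);\mathbb R^n)$. Itô's formula expresses the martingale part $M_t$ of $F(Y^\varepsilon)$ as a functional of the trajectory. The same functional of the reversed trajectory gives a variable $\widehat M_t$ with the same law, and
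$$F(Y^\varepsilon(t))-F(Y^\varepsilon(0))=\tfrac12(M_t-\widehat M_t).$$
Since $\langle M\rangle_t=\int_0^t\|\nabla F(Y^\varepsilon(s))\|^2ds$, the Burkholder–Davis–Gundy inequality gives (2.5). Finite-dimensional projection and mollification extend it to $\mathcal D$. ∎

The next lemma uses a decomposition into cycles, as in [8, 1].

**Lemma 2.2.** *The Prokhorov distance between $\mu^\varepsilon$ and $\mu$ in $\mathcal C$ is $O(\varepsilon^{1/50})$.*

*Proof.* First take $\varepsilon=1$, write $h=h^1$, and let $T_R$ be the hitting time of $\{h=R\}$. By (2.1), the generator applied to $\varrho$ is at least $1$ on $\{\varrho<r_0\}$ if $r_0$ is small. So the process reaches $\{\varrho\ge r_0\}$ in mean time at most $r_0$. Together with interior ellipticity, this gives $\sup_{h(y)<1}E_yT_1<\infty$.

For small $r_0$, the process started in $\Omega_0$ reaches $\{\varrho\ge r_0\}$ before $T_{1/2}$ with probability at least $1/2$. By Harnack's inequality in $\Omega\cap\{h<1\}$, the laws of $X^1(T_1)$ for starting points in $\Omega_0$ therefore dominate a common measure of mass $c>0$.

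Let $f_R(y)=P_y(X^1(T_R)\in\Omega_i)$ for $R\geq1$. From $\{h=1\}$ the process returns to $\Omega_0$ before $T_R$ with probability $1-1/R$. Hence
$$\operatorname{osc}_{\Omega_0}f_R\le(1-c)(\operatorname{osc}_{\Omega_0}f_R+1/R),$$
and this oscillation is $O(1/R)$. Each arrival at height $R$ leads to height $2R$ before $\Omega_0$ with probability $1/2$. So $f_{2R}(O)$ is an average of values of $f_R$ on $\Omega_0$. Since $f_R(O)\to p_i$ by [1], summation over dyadic scales gives
$$\sup_{\Omega_0}|f_R-p_i|\le C/R. \tag{2.6}$$

Now let $r=\varepsilon^{1/3}$ and $m=\lceil\varepsilon^{-1/2}\rceil$. Split $X^\varepsilon$ into alternating climbs from $\Omega_0^\varepsilon$ to $\{h^\varepsilon=r\}$ and descents back to $\Omega_0^\varepsilon$. Split a Walsh Brownian motion $X$ likewise.

The height during a descent is a stopped Brownian motion independent of the past. By (2.6) with $R=r/\varepsilon$, we can couple the processes so that their first $m$ descents have the same branches and height paths, except with probability $Cm/R\le C\varepsilon^{1/6}$. These descents together last longer than $2$, except with probability $C/(mr)\le C\varepsilon^{1/6}$.

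In unscaled units, a climb contains on average $R$ passages from $\Omega_0$ to $\{h=1\}$. Each has bounded mean duration and is followed by a stay in a tube of mean duration $R-1$. So a rescaled climb has mean duration $O(r^2)$, as it does for $X$.

With probability $1-O(\varepsilon^{1/12})$, the first $m$ climbs of each process therefore last at most $\varepsilon^{1/12}$ in total. Then every $x\le1$ has a partner $x'$ with $|x-x'|\le 2\varepsilon^{1/12}$ and $|X^\varepsilon(x)-X(x')|\le Cr$. The $1/3$-Hölder norm of $X$ has all moments, and the assertion follows. ∎

## 3. Test functions on the path space of a spider

An *$(M,a)$-coloring* of $\Gamma$ is a family of $M$ disjoint nonempty sets of branches, called colors $1,\dots,M$, each of weight at most $1/M$ and together of weight at least $a$. Some branches may remain uncolored. In this section $\Gamma$ carries such a coloring, and $w$ is a Walsh Brownian motion on $[0,1]$ started from an arbitrary point other than $O$. In the proofs of Lemmas 3.1 and 3.2, constants depend only on their subscripts.

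We shall use a small ball estimate. If $|w|$ is, on an interval $J$, the modulus of a Brownian motion or bridge in some dimension, then
$$P\Big(\int_J|w|\,dx\le r|J|^{3/2}\Big)\le C_qr^q,\qquad q\in\mathbb N. \tag{3.1}$$
Indeed, condition one coordinate on its values at $q+1$ equally spaced points. Its integrals over the $q$ subintervals are then independent Gaussian variables of variance $(|J|/q)^3/12$.

A path is *pure* if it avoids $O$. For an impure path, let $d$ and $g$ be its first and last zeros, let $\ell=g-d$, and call $\mathfrak f=(w(0),d,g,w(1))$ its *frame*. The *frame colors* are the colors, if any, of $w(0)$ and $w(1)$.

Given $\mathfrak f$, the modulus of $w$ consists of independent three-dimensional Bessel bridges on $[0,d]$ and $[g,1]$ and a reflected Brownian bridge on $[d,g]$. The excursions of the latter, called *inner*, choose their branches independently with probabilities $p_i$. The intervals $[0,d)$ and $(g,1]$ are the *outer* excursions. We write $E_{\mathfrak f}$ for conditional expectation given the frame, and put
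$$\rho(w)=\ell^{-1/8}\,\mathbf 1_{\{d\le3/4,\ g\ge1/4\}},$$
with $\rho=0$ for pure paths.

Divide $[0,1]$ into $K$ equal *cells* $J$, and put
$$\rho_J=\rho(w^J),\qquad \sigma=1+(K\ell)^{-1/8}.$$
If $\rho\ne0$, then $\sigma\le2\rho$. For small $\lambda>0$, put
$$\Lambda=\log(1/\lambda),\qquad \delta=\Lambda^{-2/3}.$$
Let $n_d$ be the number of colored inner excursion intervals $e$ with $|e|\ge3\lambda$ and $\operatorname{dist}(d,e)\le|e|$. Define $n_g$ similarly.

**Lemma 3.1.** *The following estimates hold for every frame.*

(i) *The $q$th moment of the number of impure cells is at most $C_qK^{q/2}$.*

(ii) *$E_{\mathfrak f}\rho_J^2\le C\sigma^2$ for every cell $J$.*

(iii) *Let $\mathcal I$ be a measurable family of intervals longer than $1/K$, determined by $\mathfrak f$, in which at most $m\ge1$ members can be pairwise disjoint. Then $E_{\mathfrak f}\sum\rho_J\le Cm\sigma$, where the sum runs over the inner excursions $e\in\mathcal I$ and the cells $J$ containing an end of $e$.*

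(iv) *As $\lambda\to0$, $E_{\mathfrak f}e^{-\delta n_d}=E_{\mathfrak f}e^{-\delta n_g}\to0$, uniformly over frames with $\ell\ge\sqrt\lambda$ and at a rate depending only on $a$.*

*Proof.* On its first half, a Brownian bridge from $0$ to $0$ has density at most $\sqrt2$ with respect to Brownian motion. We use this fact, together with time reversal, throughout.

(i) A Brownian motion started at $0$ has a zero in the $l$th following cell with probability at most $Cl^{-1/2}$. So the expected number of cells with zeros is at most $C\sqrt K$. The strong Markov property at the first zero in each cell gives the bound $q!(C\sqrt K)^q$ for the $q$th moment.

(ii) Let $G$ be the last zero before $\min(s,l)$ of a bridge of length $l$. The arcsine law gives
$$EG^{-1/4}\le C\min(s,l)^{-1/4}.$$
If $J\ni d$ and $\rho_J\ne0$, at least a quarter of $J$ lies to the right of $d$. Taking $s=1/(4K)$ and $l=\ell$ gives (ii). The case $J\ni g$ is symmetric.

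If $J\subset(d,g)$, stop at the first zero in $J$. Unless $\rho_J=0$, this zero lies in the first three quarters of $J$, and the remaining bridge has length at least $1/(4K)$. So the conditional expectation of $\rho_J^2$ at this stopping time is at most $C$.

(iii) The cells containing $d$ or $g$ are covered by (ii). If a cell $J\subset(d,g)$ contains the right end of an excursion in $\mathcal I$, that end is the first zero in $J$. This event is known at the stopping time just used, and it occurs for at most $m$ cells. The conditional bound therefore applies. Left ends are treated by time reversal.

(iv) It suffices to consider a Walsh Brownian motion from $O$ up to time $\sqrt\lambda/2$. Let $D_0$ be its first zero after $3\lambda$, and $D_{l+1}$ its first zero after $2D_l$. The ratios $D_{l+1}/D_l$ are independent and identically distributed, and their logarithms are integrable.

If $D_{l+1}\ge4D_l$, the excursion ending at $D_{l+1}$ starts before $2D_l$ and has length at least $2D_l$. It is then counted in $n_d$ provided it is colored, which happens independently with probability at least $a$. By the law of large numbers, $n_d\ge ca\Lambda$ with probability tending to one. Since $\delta\Lambda\to\infty$, (iv) follows. ∎

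We now define the functionals. Fix smooth functions $\chi,\omega,\psi:\mathbb R\to[0,1]$ such that

- $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[2/3,\infty)$;
- $\omega=0$ on $(-\infty,1]$ and $\omega=1$ on $[2,\infty)$;
- $\psi=1$ on $[-2,2]$ and $\psi=0$ outside $[-3,3]$.

Let $\zeta=(\zeta_1,\dots,\zeta_M)$ be nonnegative functions on $[0,1]$, constant on cells, with $\sum\zeta_j\le1$. Put $m_j=\int\zeta_j$ and $\bar x_j=m_j^{-1}\int x\zeta_j(x)\,dx$, and define
$$S(x)=\exp\Big(-\delta\sum_j\omega\Big(\frac{m_j}\lambda\Big)\psi\Big(\frac{x-\bar x_j}{m_j}\Big)\Big),\qquad T_i(\zeta)=\chi\Big(\int_0^1\zeta_iS\,dx\Big).$$
Terms with $m_j\le\lambda$ are zero. The weight $S$ is close to $1$ on average, because
$$\int_0^1(1-S)\,dx\le6\delta\sum_j m_j\le6\delta. \tag{3.2}$$
It will, however, be small at the ends of long excursions.

The map $T$ is smooth, and $\sum T_i\le1$ because at most one $m_i$ exceeds $1/2$. The functional derivatives of $m_j$ and $\bar x_j$ with respect to $\zeta_j(x)$ are $1$ and $(x-\bar x_j)/m_j$. So the functional derivative of $T_i$ satisfies
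$$|D_jT_i(x)|\le C\,\mathbf 1_{\{m_i>1/2,\ m_j\ge\lambda\}}\Big[\mathbf 1_{\{i=j\}}S(x)+\delta\Big(1+\frac{|x-\bar x_j|}{m_j}\Big)\frac1{m_j}\int_{|z-\bar x_j|\le3m_j}\zeta_i(z)\,dz\Big]. \tag{3.3}$$
In particular, $|D_jT_i|\le C/\lambda$.

Choose smooth functions $\theta_j\ge0$ on $\mathbb R^n\setminus\{O\}$, homogeneous of degree zero and with $\sum\theta_j\le1$, such that $\theta_j$ equals $1$ near the branches of color $j$ and $0$ near all the others. Define
$$Z_j^0(w)=\frac1{\|w\|^2}\int_0^1|w|^2\theta_j(w)\,dx,\qquad Z^{k+1}(w)=T(\zeta),\quad\text{where }\zeta=Z^k(w^J)\text{ on }J.$$
Almost surely, these functions are $C^1$ in an $H$-neighborhood of $w$. At a $\Gamma$-valued path, direct differentiation gives
$$\|\nabla Z_j^0(w)\|^2=4Z_j^0(1-Z_j^0)/\|w\|^2. \tag{3.4}$$
Let $\kappa_{ij}(J)$ be the average of $D_jT_i$ over $J$. The map $w\mapsto w^J$ is $K$ times an isometry on $L^2(J)$, and distinct cells are orthogonal. Hence
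$$\|\nabla Z_i^{k+1}(w)\|^2=\sum_J\Big\|\sum_j\kappa_{ij}(J)\,(\nabla Z_j^k)(w^J)\Big\|^2. \tag{3.5}$$

From now on $\delta\le1/200$ and $K\ge\lambda^{-2}$. By (3.2), (3.4) and induction, a pure path has $\nabla Z^k_j=0$, and $Z^k_j$ is the indicator that it has color $j$.

If an impure path has $\rho=0$, the pure cells in one outer excursion cover a length of at least $3/4-1/K$. By (3.2), every argument of $\chi$ then lies outside $[1/2,2/3]$. Thus
$$\nabla Z^k(w)=0\qquad\text{if }\rho(w)=0\text{ and }k\ge1. \tag{3.6}$$

**Lemma 3.2.** *There are $\lambda$, $K$ and $A$, depending only on $a$, such that for $M=K^{14}$, all $k\ge1$ and all colors $i$,*
$$E_{\mathfrak f}\|\nabla Z_i^k(w)\|^2\le A2^{-k}\rho\times\begin{cases}1,&\text{if $i$ is a frame color},\\ K^{-4},&\text{otherwise}.\end{cases} \tag{3.7}$$

*Proof.* By (3.6) we may assume $\rho\ne0$, so that $\rho\ge1$. Let $\mathcal G$ be generated by the values of $w$ at the grid points $l/K$, the set of impure cells, and the frames of the corresponding paths $w^J$. This $\sigma$-field contains $\mathfrak f$. By the Markov property, given $\mathcal G$, an impure $w^J$ is a Walsh Brownian motion conditioned only on its frame.

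Call an excursion *marked* if its interval contains a grid point. There are at most $K+1$ marked excursions. Their intervals and colors are $\mathcal G$-measurable, and every pure cell lies in one of them.

One of the three pieces of an impure $w^J$ has length at least $1/3$. So (3.1) gives $E[\|w^J\|^{-2}\mid\mathcal G]\le C$. By (3.4) and (3.5), once $\lambda$ and $K$ are fixed, (3.7) holds for $k=1$ with a suitable $A$.

Assume now that (3.7) holds for $k$ and all starting points, and write $A_k=A2^{-k}$. If $b_j(J)\ge|\kappa_{ij}(J)|$ are $\mathcal G$-measurable, then (3.5) and Minkowski's inequality give
$$E\big[\|\nabla Z_i^{k+1}\|^2\mid\mathcal G\big]\le A_k\sum_J\rho_J\Big(\sum_{j\in\partial J}b_j(J)+K^{-2}\sum_{j\notin\partial J}b_j(J)\Big)^2. \tag{3.8}$$
Here $\partial J$ denotes the set of frame colors of $w^J$, that is, the colors of the marked excursions with an end in $J$.

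*Step 1: exceptional events.* Let $B_1$ be the event that more than $\lambda^3K$ cells are impure. Let $B_2$ be the event that some marked inner excursion has color $i$ or shares its color with another marked excursion. Both events belong to $\mathcal G$. By Lemma 3.1(i) and a union bound,
$$P_{\mathfrak f}(B_1)\le C_{\lambda,q}K^{-q}\quad\text{for all }q,\qquad P_{\mathfrak f}(B_2)\le K^2/M=K^{-12}.$$

On $B_1$ take all $b_j=C/\lambda$. Outside $B_1$, a color carried by no marked excursion has $m_j\le\lambda^3$, so we can take $b_j=0$ for it. The second term in the parenthesis in (3.8) is then at most $C_\lambda/K$, and the first is at most $C_\lambda$.

By Lemma 3.1(ii) and the Cauchy–Schwarz inequality, the contribution of $B_1\cup B_2$ to the expectation of (3.8) is at most
$$C_\lambda A_k\rho\,K\big(M^2P_{\mathfrak f}(B_1)^{1/2}+P_{\mathfrak f}(B_2)^{1/2}\big)\le C_\lambda K^{-5}A_k\rho. \tag{3.9}$$
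If $i$ is not a frame color, then $m_i\le\lambda^3$ outside $B_1\cup B_2$, so the gradient vanishes there. In that case (3.9) bounds the whole expectation.

*Step 2: the coefficients outside $B_1\cup B_2$.* Let $i$ be a frame color. Among the marked excursions it is carried only by outer ones, and every other color is carried by at most one. For a colored marked excursion $e$, of color $j$ and with an end in $J$, we find a bound $b(e,J)$ for $|\kappa_{ij}(J)|$.

Suppose first that $j\ne i$. Then $\zeta_j=\mathbf 1_e$ outside a set of measure at most $\lambda^3$. If $|e|<\lambda/2$, then $m_j<\lambda$ and we take $b(e,J)=0$. Otherwise, whenever $m_j\ge\lambda$,
$$\big|m_j-|e|\big|\le\lambda^3,\qquad|\bar x_j-\operatorname{mid}(e)|\le\lambda^2. \tag{3.10}$$
Hence $|x-\bar x_j|\le m_j$ on $J$, and (3.3) allows $b(e,J)=C\delta$.

Call an inner excursion *far* if $\operatorname{dist}(e,\{d,g\})>3|e|$, and *near* otherwise. For a far excursion, (3.10) shows that the interval of integration in (3.3) lies in $[d,g]$. There $\zeta_i$ vanishes outside the impure cells. So we can improve the bound to $b(e,J)=C\delta\lambda^2$.

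Finally let $j=i$, so that $e$ is outer, and suppose that its end in $J$ is $d$. The excursions counted in $n_d$ are marked and have distinct colors. By (3.10), each such color $l$ has $m_l\ge2\lambda$ and $|x-\bar x_l|\le2m_l$ on $J$. Thus $S\le e^{-\delta n_d}$ on $J$. Since (3.3) vanishes unless $m_i>1/2$, we can take
$$b(e,J)=C(e^{-\delta n_d}+\delta).$$
The same holds at $g$ with $n_g$.

*Step 3: contraction.* Disjoint near intervals whose lengths agree within a factor two are bounded in number. So there are at most $C\Lambda$ near excursions of length at least $\lambda/2$. There are at most $2/\lambda$ far ones of such length.

Apply Lemma 3.1(iii) to these two families. For the outer excursions, apply Lemma 3.1(ii) and the Cauchy–Schwarz inequality. We obtain
$$Q:=E_{\mathfrak f}\Big[\mathbf 1_{(B_1\cup B_2)^c}\sum_{(e,J)}b(e,J)^2\rho_J\Big]\le C\sigma\big((E_{\mathfrak f}e^{-\delta n_d})^{1/2}+\delta^2\Lambda\big).$$
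Here $\delta^2\Lambda=\Lambda^{-1/3}$. If $\ell\ge\sqrt\lambda$, the last parenthesis tends to zero with $\lambda$ by Lemma 3.1(iv), and $\sigma\le2\rho$. If $\ell<\sqrt\lambda$, the parenthesis is at most $2$, and
$$\sigma=(\ell^{1/8}+K^{-1/8})\rho\le2\lambda^{1/16}\rho.$$
We can therefore fix $\lambda$, depending only on $a$, such that $Q\le\rho/16$ for all $K\ge\lambda^{-2}$.

At most two marked excursions have an end in a given cell. For a frame color $i$, (3.8) and (3.9) now give
$$E_{\mathfrak f}\|\nabla Z_i^{k+1}\|^2\le A_k\big(4Q+C_\lambda K^{-1}\rho+C_\lambda K^{-5}\rho\big).$$
For large $K$ this is at most $A_k\rho/2$, and (3.9) is at most $K^{-4}A_k\rho/2$. This completes the induction. ∎

We write $M(a)$ for the number $M$ of Lemma 3.2.

**Proposition 3.3.** *Suppose that $\Gamma$ has an $(M(a),a)$-coloring. Then there are $C_1\ge2$ and functions $F_k\in\mathcal D$, $k\ge1$, with values in $[0,1]$, such that $\nabla F_k$ is bounded by $C_1^k$ and is $C_1^k$-Lipschitz. Uniformly in the starting point of $w$,*
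$$E\|\nabla F_k(w)\|^2\le C2^{-k},\qquad P\big(w\text{ is pure},\ F_k(w)\ne\mathbf 1_{\{w\text{ has color }1\}}\big)\le C2^{-k}.$$

*Proof.* The strong Markov property at $d$ and the arcsine law give $E\rho\le C$. So $Z_1^k$ satisfies both displayed estimates, and it remains to remove its singularities.

Define $F_k$ in the same way as $Z_1^k$, but start the recursion from $\omega(2^k\|w\|^2)Z^0(w)$. The gradient of this function, and the Lipschitz constant of that gradient, are at most $C2^k$. Since $T$ has bounded first and second derivatives, the chain rule gives the bounds $C_1^k$.

The functions $F_k$ and $Z_1^k$ agree near $w$ unless $\|w^J\|^2\le2^{1-k}$ for one of the $K^k$ intervals of generation $k$. By (3.1), this event has probability at most $C_qK^k2^{-qk/2}$. Taking $q$ large proves the assertion. ∎

## 4. The case of $N$-spiders

For $0<\alpha\le1$ put $p_*(\alpha)=\alpha/(2M(\alpha/2))$. In this section we assume that
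$$\sum_{i:\ p_i\le p_*(\alpha)}p_i\ge\alpha\qquad\text{for some }\alpha\in(0,1]. \tag{4.1}$$
For equal weights this holds whenever $N\ge1/p_*(1)$.

Let $M=M(\alpha/2)$. Collecting the branches in (4.1) one at a time, we can form $M$ groups with weights in $[\alpha/(2M),\alpha/M]$. This is an $(M,\alpha/2)$-coloring, so Proposition 3.3 applies.

We say that two $\Gamma$-valued paths have the same *itinerary* if they have the same zero set and lie in the same branch at every other point.

**Lemma 4.1.** *There is $\gamma_0>0$ with the following property. Let $Y^\varepsilon$ be any Langevin processes whose marginals $\nu^\varepsilon$ are within Prokhorov distance $r_\varepsilon$ of $\mu$ in $H$, where $0<r_\varepsilon\to0$. Let $(w,w')$ be a limit in law in $H^2$, along a subsequence, of $(Y^\varepsilon(0),Y^\varepsilon(t_\varepsilon))$.*

(i) *If $t_\varepsilon\le r_\varepsilon^{-\gamma_0}$, then $w$ and $w'$ almost surely have the same zero set.*

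(ii) *If $t_\varepsilon=t$ is fixed, they almost surely have the same itinerary.*

*Proof.* (i) Let $k$ be the largest integer with $C_1^{2k}\le r_\varepsilon^{-1/2}$. For a closed rational interval $I\subset(0,1)$, put $\Phi_\varepsilon(w)=F_k(w^I)$. Both the supremum and the Lipschitz constant of $\|\nabla\Phi_\varepsilon\|^2$ are at most $C_Ir_\varepsilon^{-1/2}$. By Strassen's coupling theorem and Proposition 3.3,
$$\int\|\nabla\Phi_\varepsilon\|^2d\nu^\varepsilon\le C_I(2^{-k}+r_\varepsilon^{1/2})\le C_Ir_\varepsilon^{2\gamma_0}, \tag{4.2}$$
with $\gamma_0>0$ independent of $I$. By (2.5), $\Phi_\varepsilon(Y^\varepsilon(t_\varepsilon))-\Phi_\varepsilon(Y^\varepsilon(0))\to0$ in $L^2$.

Choose paths $w_\varepsilon,w'_\varepsilon$, each of law $\mu$, which are within $2r_\varepsilon$ of $Y^\varepsilon(0)$ and $Y^\varepsilon(t_\varepsilon)$, respectively, with probability tending to one. Then $\Phi_\varepsilon(w_\varepsilon)-\Phi_\varepsilon(w'_\varepsilon)\to0$ in probability. The pairs $(w_\varepsilon,w_\varepsilon')$ have fixed marginals, so they converge in law to $(w,w')$ also in $\mathcal C^2$.

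Consider the event that both paths are pure on $I$ and exactly one has color $1$ there. It is open among pairs of $\Gamma$-valued paths. By Proposition 3.3 its probability for $(w_\varepsilon,w_\varepsilon')$ tends to zero, so it has probability zero for $(w,w')$. Thus, almost surely, wherever $w$ and $w'$ are both nonzero, either both have color $1$ or neither has.

Every neighborhood of a zero $x$ of $w$ contains excursions of color $1$ and excursions of color $2$. The zero set of $w'$ is nowhere dense. Hence $w'(x)$ lies both in a branch of color $1$ and in a branch not of color $1$, which forces $w'(x)=O$. Exchanging $w$ and $w'$ proves (i).

(ii) Fix $m$. Along a further subsequence, $(Y^\varepsilon(lt/m))_{0\le l\le m}$ converges in law to some $(w_l)_{0\le l\le m}$. By (i), all the $w_l$ have the same zero set.

If a rational interval $I$ avoids this set and its branch changes from $w_l$ to $w_{l+1}$, then
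$$\Big|\int_I(w_{l+1}-w_l)\,dx\Big|\ge c\int_I|w_l|\,dx,$$
where $c>0$ depends only on the directions $e_i$. By (3.1), and by (2.5) with $q=4$ for linear functions, the probability of such a change is at most
$$P\Big(\int_I|w_l|\,dx\le m^{-1/8}\Big)+Cm^{1/2}(t/m)^2=O(m^{-3/2}).$$
Sum over $l$ and let $m\to\infty$. ∎

To describe the limit we recall the equation with reflection. On a bounded interval, with a continuous nonnegative initial condition and fixed ends, there is a unique pair $(R,\eta)$ such that
$$\partial_tR=\tfrac12\partial_x^2R+\dot B+\eta,\qquad R\ge0,\qquad\int R\,d\eta=0. \tag{4.3}$$
Here $\dot B$ is a scalar space–time white noise, $R$ is continuous, and $\eta$ is a nonnegative measure [18]. The three-dimensional Bessel bridge between the end values is invariant. This is proved in [23] for zero end values; see [19] for general ones.

Let $X$ have law $\mu$ and be independent of $\xi$. Define $Y$ as follows.

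- If $X(x)=O$, then $Y(t,x)=O$ for all $t$.
- On an excursion interval of $X$ in the branch $I_i$, including the last, incomplete one, $Y=Re_i$. Here $R$ solves (4.3) on that interval, with noise $\langle\xi,e_i\rangle$ and initial condition $|X|$.

Given $X$, these pieces are independent. Given only the itinerary and $X(1)$, the initial pieces are independent Bessel bridges. Hence $Y(t)$ has law $\mu$ for every $t$.

**Theorem 4.2.** *Assume (4.1). Realize $X^\varepsilon$ and $X$ so that $X^\varepsilon\to X$ in probability in $\mathcal C$, and let $\xi$ be independent of all of them. Then the solutions of (2.4) satisfy, for every $t\ge0$,*
$$\sup_{0\le x\le1}|Y^\varepsilon(t,x)-Y(t,x)|\longrightarrow0\qquad\text{in probability as }\varepsilon\downarrow0.$$

*Proof.* For each $s$, the pairs $(X,Y^\varepsilon(s))$ are tight in $\mathcal C^2$. By Lemmas 2.1 and 4.1, the two components of any limit have the same itinerary. The function
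$$G(w,w')=\max\{|w'(x)|:w(x)=O\}$$
is upper semicontinuous, so $G(X,Y^\varepsilon(s))\to0$ in probability. Stationarity and (2.3) give uniform integrability. Hence
$$E\int_0^tG(X,Y^\varepsilon(s))\,ds\to0. \tag{4.4}$$

Fix a rational $x_0\in(0,1)$. Let $(x_1,x_2)$ be the excursion interval of $X$ containing it, and let $I_i$ be its branch. On $[0,t]\times[x_1,x_2]$ consider the continuous function
$$D=(h^\varepsilon\mathbf 1_{\Omega_i^\varepsilon})(Y^\varepsilon)-R.$$
On the open set $\{D>0\}$ the string is in $\Omega_i^\varepsilon$, where $\langle\nabla V^\varepsilon,e_i\rangle=0$. The noises cancel there, and
$$(\partial_t-\tfrac12\partial_x^2)D=-\eta\le0$$
in the sense of distributions.

At time $0$, and at the end $x_2$ if $x_2=1$, we have $D\le\|X^\varepsilon-X\|_\infty$. At an end which is a zero of $X$, we have $D(s,\cdot)\le G(X,Y^\varepsilon(s))$. The exit time from $(x_1,x_2)$ of a Brownian motion started at $x_0$ has a bounded density. The maximum principle therefore gives
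$$D(t,x_0)\le\|X^\varepsilon-X\|_\infty+C(x_0,x_1,x_2)\int_0^tG(X,Y^\varepsilon(s))\,ds.$$
The random constant is finite and does not depend on $\varepsilon$.

By Lemma 4.1(ii), $Y^\varepsilon(t,x_0)\in\Omega_i^\varepsilon$ with probability tending to one. With (2.3) and (4.4), this yields
$$\big(|Y^\varepsilon(t,x_0)|-|Y(t,x_0)|\big)^+\to0\qquad\text{in probability}.$$

Let $(w,w',w'')$ be any limit in law in $\mathcal C^3$ of $(X,Y(t),Y^\varepsilon(t))$. All three paths have the same itinerary, and $|w''(x_0)|\le|w'(x_0)|$ for every rational $x_0\in(0,1)$. But $w'$ and $w''$ both have law $\mu$, so these inequalities are almost surely equalities. Hence $w'=w''$, which proves the theorem. ∎

**Theorem 4.3.** *Assume (4.1). There are $\gamma,c>0$ such that the following hold.*

(i) *If $t_\varepsilon\le\varepsilon^{-\gamma}$, then every limit in law of the pair $(Y^\varepsilon(0),Y^\varepsilon(t_\varepsilon))$ given by (2.4) consists of two paths with the same zero set.*

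(ii) *For small $\varepsilon$, every constant $A_\varepsilon$ in a Poincaré inequality*
$$\operatorname{Var}_{\mu^\varepsilon}F\le A_\varepsilon\int\|\nabla F\|^2d\mu^\varepsilon,\qquad F\in\mathcal D,$$
*satisfies $A_\varepsilon\ge c\,\varepsilon^{-\gamma}$.*

*Proof.* By Lemma 2.2 we can take $r_\varepsilon=C\varepsilon^{1/50}$ in Lemma 4.1, which gives (i). For (ii), use the functions $\Phi_\varepsilon$ of that lemma. Under $\mu$, the path is pure of color $1$ on $I$ with positive probability, and the same is true for color $2$. So Proposition 3.3 and the coupling give $\liminf\operatorname{Var}_{\mu^\varepsilon}\Phi_\varepsilon>0$. Now apply (4.2). ∎

The field $\varepsilon^{-1}Y^\varepsilon(\varepsilon^4t,\varepsilon^2x)$ is a string of length $L=\varepsilon^{-2}$ in the fixed domain $\Omega$. By Theorem 4.3, it retains its macroscopic contact set with the junction at time $L^{2+\gamma/2}$. A free string relaxes in time of order $L^2$.

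**Theorem 4.4.** *Assume (4.1).*

(i) *For every Langevin process with marginal $\mu$, the itineraries at any two fixed times agree almost surely. In particular, no such process is ergodic.*

(ii) *On no Gaussian probability space is there an $H$-valued random variable of Malliavin class $\mathbb D^{1,2}$ with law $\mu$.*

*Proof.* Assertion (i) is Lemma 4.1(ii) for a constant sequence.

For (ii), suppose that $\Psi$ is such a variable, and let $\Phi_k(w)=F_k(w^{[1/2,1]})$. The Gaussian $L^1$ Poincaré inequality [20], the chain rule and the Cauchy–Schwarz inequality give
$$E|\Phi_k(\Psi)-E\Phi_k(\Psi)|\le C\,\|\Psi\|_{\mathbb D^{1,2}}\Big(\int\|\nabla\Phi_k\|^2d\mu\Big)^{1/2}\to0.$$
This is impossible, because $\Phi_k(\Psi)$ takes each of the values $0$ and $1$ with probability bounded away from zero for large $k$. ∎

**Remark 4.5.** Let $\Omega$ be a straight cylinder, with $U$ invariant along its axis. The axial component of (2.4) then solves the linear stochastic heat equation, and its zeros move. Now attach side tubes at one point, with total weight $\alpha$ and individual weights at most $p_*(\alpha)$. Then (4.1) holds, however small $\alpha$ is, and the whole zero set freezes. This includes the ends of the excursions in the original tube.

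## 5. The case of general graphs

Let $\mathbf G\subset\mathbb R^n$ be a finite connected graph with straight edges. Let $\mu_{\mathbf G}$ be the law on $\mathcal C$ of Brownian motion on $\mathbf G$, started from a fixed point, with positive Kirchhoff weights summing to one at each vertex. Laws of this kind are the thin-tube limits of [8] and [1, Section 4].

Put $p_0=1/(4M(1/8))$, which is an absolute constant. With equal weights, the next theorem covers every graph of sufficiently large minimal degree, for instance the edge graph of a cube of high dimension.

**Theorem 5.1.** *Assume that all the Kirchhoff weights are at most $p_0$. Let $Y^\varepsilon$ be Langevin processes whose marginals converge weakly in $H$ to $\mu_{\mathbf G}$. Then, for every $t$, every limit in law $(w,w')$ of $(Y^\varepsilon(0),Y^\varepsilon(t))$ satisfies*
$$w^{-1}(\mathbf e)=w'^{-1}(\mathbf e)\qquad\text{for every closed edge }\mathbf e,\quad\text{almost surely}.$$

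*Proof.* Fix an edge $\mathbf e$ with ends $v_1,v_2$, and let $M=M(1/8)$. On the spider formed by the edges at $v_l$, give color $1$ to $\mathbf e$ alone. From the remaining edges form $M-1$ colors with weights in $[1/(4M),1/(2M)]$. This is an $(M,1/8)$-coloring. Let $F_k^l$ be the corresponding functions of Proposition 3.3.

Choose $r>0$ such that the balls $B(v,3r)$ around the vertices are disjoint and each meets only the edges at its center. Let $\vartheta_l$ be smooth, equal to $1$ on $B(v_l,r)$ and supported in $B(v_l,2r)$. Let $\vartheta_0\in C_c^\infty(\mathbb R^n)$ equal $1-\vartheta_1-\vartheta_2$ near $\mathbf e$ and vanish near every other edge.

Fix $x\in(0,1)$. For small $s>0$, put $I=[x,x+s]$ and $k=\lceil s^{-1/2}\rceil$. With $\bar w$ the mean of $w$ over $I$, define
$$\Phi_s(w)=\vartheta_0(\bar w)+\sum_{l=1,2}\vartheta_l(\bar w)\,F_k^l\big((w-v_l)^I\big).$$

Except with probability $Ce^{-c/s}$, the oscillation of $w$ on $I$ is below a small fixed number. In that case, if $\bar w\in\operatorname{supp}\vartheta_l$ with $l\in\{1,2\}$, the path agrees on $I$ with a Walsh Brownian motion about $v_l$. If moreover $\nabla\vartheta_l(\bar w)\ne0$, it is pure on $I$. Then $F_k^l=\mathbf 1_{\{w(x)\in\mathbf e\}}$, except with probability $C2^{-k}$, and the terms containing gradients of the $\vartheta$'s cancel. Proposition 3.3 therefore gives
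$$\int\|\nabla\Phi_s\|^2d\mu_{\mathbf G}\le Cs^{-2}\big(2^{-k}+C_1^{2k}e^{-c/s}\big)\to0\qquad\text{as }s\downarrow0.$$
Since $w(x)$ is almost surely not a vertex, it also gives $\Phi_s(w)\to\mathbf 1_{\{w(x)\in\mathbf e\}}$ in probability.

For fixed $s$, inequality (2.5) with $q=2$ and $F=\Phi_s$ passes to the limit pair $(w,w')$. Letting $s\downarrow0$, we find that almost surely $w(x)\in\mathbf e$ if and only if $w'(x)\in\mathbf e$.

Every visit to a vertex is an accumulation point of excursions into each adjacent edge. So each of the sets $w^{-1}(\mathbf e)$ and $w'^{-1}(\mathbf e)$ is the closure of its rational points in $(0,1)$. The two sets are therefore equal. ∎
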